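\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bu}{\mathbf u}
\newcommand{\gS}{g_{\mathbb S^2}}

\title{Naked singularities from smooth data for the Einstein--Yang--Mills--dilaton equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the $SU(2)$ Einstein--Yang--Mills--dilaton equations in $3+1$ dimensions, we construct infinitely many self-similar solutions which have a regular center and are smooth across the past light cone of their singularity. They exist for every dilaton coupling $\gamma$ above the string value $\gamma=1$, and this range is sharp within the self-similar class considered. By truncation we obtain $C^\infty$ asymptotically flat characteristic data whose development contains a naked singularity.
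\end{abstract}

\maketitle

\section{Introduction}

We consider Einstein's equations coupled to an $SU(2)$ Yang--Mills field with curvature $F$ and a dilaton $\phi$,
\begin{equation}\label{EYMd}
\mathrm{Ric}-\tfrac12Rg=\tfrac c2\,T,\qquad \Box_g\phi=\tfrac14e^{\phi}|F|^2,\qquad D^\mu(e^\phi F_{\mu\nu})=0,
\end{equation}
where
\[
T_{\mu\nu}=\partial_\mu\phi\,\partial_\nu\phi-\tfrac12g_{\mu\nu}|\nabla\phi|^2+e^\phi\big(\langle F_{\mu\alpha},F_\nu{}^\alpha\rangle-\tfrac14g_{\mu\nu}|F|^2\big).
\]
The Lagrangian is $R-\frac c2|\nabla\phi|^2-\frac c4e^\phi|F|^2$. We write $c=\gamma^{-2}$, where $\gamma>0$ is the dilaton coupling in its usual normalization, so that the heterotic string has $\gamma=1$. We work in spherical symmetry with the magnetic ansatz
\begin{equation}\label{sph}
g=g_2+r^2\gS,\qquad A=w\,\tau_1\,d\vartheta+(\cos\vartheta\,\tau_3+w\sin\vartheta\,\tau_2)\,d\varphi .
\end{equation}
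Here $\tau_a$ is an orthonormal basis of $\mathfrak{su}(2)$ with $[\tau_a,\tau_b]=\epsilon_{abc}\tau_c$, and $r,w,\phi$ are functions on the two-dimensional quotient, whose metric is $g_2$.

The equations are invariant under $(g,A,\phi)\mapsto(\lambda^2g,A,\phi+2\log\lambda)$. We call a solution \emph{self-similar} if, away from the cones on which the homothety $\partial_\sigma$ is null, it has the form
\begin{equation}\label{css}
g=r^2\big(f(\eta)(-d\sigma^2+d\eta^2)+\gS\big),\quad r=e^{\sigma+\ell(\eta)},\quad w=w(\eta),\quad e^\phi=4r^2e^{\chi(\eta)} .
\end{equation}
For $\gamma>1$ there is the explicit example
\begin{equation}\label{throat}
g=-r^{2c}dt^2+(1+c)^2dr^2+r^2\gS,\qquad w=0,\qquad e^\phi=\frac{4r^2}{1+c}.
\end{equation}
It describes the extremal magnetic dilaton black hole of \cite{GM,GHS} near its singularity, and it is singular along $r=0$ at all times. We show that \eqref{throat} is a limit of self-similar solutions with a regular center, and that these produce naked singularities from smooth data.

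\subsection{The main result}

\begin{theorem}\label{T1}
Let $\gamma>1$. There is an $n_0$ such that, for every integer $n\ge n_0$, Eq.~\eqref{EYMd} has a $C^\infty$ self-similar solution with the following properties.
\begin{enumerate}
\item[(i)] The center is regular and ends at a singularity $\mathcal O$. Along the center $R=-2c/t^2$, where $t$ is the proper time left until $\mathcal O$.
\item[(ii)] The solution is analytic across the past light cone of $\mathcal O$. On each outgoing radial light ray, $w$ has exactly $n$ zeros strictly inside this cone.
\item[(iii)] We have $|\nabla r|^2>0$ everywhere, so no sphere of symmetry is trapped. Every outgoing radial light ray reaches $r=\infty$.
\end{enumerate}
If $\gamma\le1$, no self-similar solution has a regular center, a smooth past light cone, and $|\nabla r|^2>0$ in between.
\end{theorem}

\begin{theorem}\label{T2}
Let $\gamma>1$ and $n\ge n_0$. There are $C^\infty$ data for Eq.~\eqref{EYMd} on a complete outgoing light cone $C$ with a regular vertex such that the following holds.
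\begin{enumerate}
\item[(i)] Outside a compact set, the data are those of a Schwarzschild light cone, with $w=1$ and constant $\phi$.
\item[(ii)] Inside and near the past light cone of $\mathcal O$, the maximal development agrees with the solution of Theorem \ref{T1}.
\item[(iii)] The development has no trapped spheres of symmetry, and all outgoing radial null geodesics are future complete.
\item[(iv)] Future null infinity is incomplete. More precisely, the ingoing radial null geodesics which leave $C$ at large $r$, with tangent normalized by $g(\,\cdot\,,\partial_r)=-1$, have uniformly bounded affine length.
\end{enumerate}
\end{theorem}

In (iv), $\partial_r$ is the generator of $C$. Thus $\mathcal O$ is a naked singularity in the sense of \cite{Chr94,Chr99,RSR}. We add three comments.

\medskip
\noindent\emph{1. Regularity.} The equation on the past light cone admits a mode of H\"older exponent $1/(1-c)$. This is the mechanism that limits the regularity of the examples in \cite{Chr94}. In our solutions it causes no loss of regularity.

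\noindent\emph{2. Other gauge groups.} Every non-abelian compact Lie algebra contains $\mathfrak{su}(2)$, and the normalization of the inner product can be absorbed into $\phi$. Hence the existence statements hold for every non-abelian compact gauge group.

\noindent\emph{3. Genericity.} We make no claim about stability. In particular, the results do not contradict weak cosmic censorship for generic data.

\subsection{Dynamical system formulation}
Throughout we write
\[
\kappa=1-c,\qquad P=e^\chi,\qquad Z=P(1-w^2)^2,\qquad y=\frac{d\ell}{d\eta}.
\]
Where $y\neq0$ we use the variable $s=-\ell$, with a dot for $d/ds$, and set
\[
a=1-y^{-2},\qquad b=f/y^2,\qquad k=\tfrac12\dot\chi^2+4P\dot w^2,\qquad \Theta=2(1-a)+b(1-cZ).
\]
As shown in Section \ref{S2}, the field equations reduce to
\begin{equation}\label{sys}
\begin{aligned}
\ddot\chi&=\Theta\dot\chi+4P\dot w^2+2b\big((1+c)Z-1\big), &\qquad \dot a&=2(1-a)(2-\Theta),\\
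\ddot w&=(\Theta-\dot\chi)\dot w-b\,w(1-w^2), & \dot b&=b\,(c\dot\chi+2\Theta-2-2c),
\end{aligned}
\end{equation}
together with the constraint
\begin{equation}\label{con}
b(1-cZ)=(1+c)a-\tfrac c2k,\qquad\text{equivalently}\qquad 2-\Theta=\kappa a+\tfrac c2k .
\end{equation}
The past light cone corresponds to $s=-\infty$ and the center to $s=+\infty$. The solution \eqref{throat}, which we call \emph{trivial}, becomes
\begin{equation}\label{triv}
w=0,\quad \chi=\chi_*:=-\log(1+c),\quad a=\frac{\xi}{1+\xi},\quad b=(1+c)^2a,\qquad \xi:=e^{2\kappa s}.
\end{equation}
For $0<c<1$ we construct in Section \ref{S3} a family of solutions, indexed by small $p\in\R^2$, which are analytic in $\xi$ at $\xi=0$. The trivial solution corresponds to $p=0$. The main step is the following result.

\begin{proposition}\label{P}
For all large $n$ there is a parameter $p^{(n)}$ whose solution exists on $\R$, satisfies the bounds \eqref{B} below, and has $\chi\to\infty$ as $s\to\infty$. The function $w$ has exactly $n$ zeros, and $p^{(n)}\to0$ as $n\to\infty$.
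\end{proposition}

\subsection{Discussion of related results}
Christodoulou \cite{Chr94} constructed self-similar naked singularities for the Einstein--scalar field system. Vacuum examples are due to Rodnianski and Shlapentokh-Rothman \cite{RSR,SR}, and charged ones to Zheng \cite{Zh}. In all of these the data have finite H\"older regularity. Examples with smooth data are known for dust \cite{Chr84} and, by Guo, Had\v zi\'c and Jang \cite{GHJ}, for perfect fluids with small sound speed. Reiterer and Trubowitz \cite{RT} gave a computer-assisted construction of Choptuik's solution in a region containing the past light cone.

The closest earlier theorem is that of Bizo\'n and Wasserman \cite{BW} for the self-gravitating $SU(2)$ sigma model. By shooting, they obtain a countable family of self-similar solutions which are analytic inside the past light cone. For sufficiently small gravitational coupling, they show that these extend to a future horizon. Theorem \ref{T1} is an analogue for a gauge theory. It gives naked singularities in the whole admissible range of the coupling, and Theorem \ref{T2} makes them asymptotically flat.

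For the Yang--Mills--dilaton system without gravity, static solutions were found in \cite{LM,Biz}; see \cite{Mai} for a rigorous classification. Donets, Streltsova and Boyadjiev \cite{DSB} observed the scale invariance behind the ansatz $e^\phi=4r^2e^\chi$ and found a nodal family of self-similar solutions numerically. They left open whether such solutions exist when gravity is included, and argued that the lowest one would then lie behind an event horizon. Theorem \ref{T1} shows that solutions with many nodes exist and are not hidden. Self-similarity for an abelian gauge field is studied in \cite{RoTo}.

\subsection{Overview of the paper}
Section \ref{S2} derives \eqref{sys} and treats $\gamma\le1$. Section \ref{S3} constructs the solutions near the past light cone and solves a hypergeometric connection problem for the linearization.

In Section \ref{S4} we replace regularity at the center by Neumann conditions at $s=L$. The key observation is that $Z$ obeys a maximum principle, which leads to bounds independent of $L$. A continuation argument in the spirit of Rabinowitz \cite{Rab} then gives solutions with a prescribed number of zeros. A monotone quantity prevents the zeros from escaping as $L\to\infty$.

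Section \ref{S5} shows that the limit has a smooth center. Section \ref{S6} treats the exterior of the light cone. Section \ref{S7} truncates the data, following the scheme of \cite{Chr94}.

\subsection{Notation and conventions}
The signature is $(-+++)$. We put $\bu=(w,\chi)$ and $\bu_*=(0,\chi_*)$. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $c$. From Section \ref{S3} on, $0<c<1$.

\section{The equations in similarity coordinates}\label{S2}

For the ansatz \eqref{sph} we have $\frac14|F|^2=r^{-2}|\nabla w|^2+\frac12r^{-4}(1-w^2)^2$. Put $Z=e^\phi(1-w^2)^2/(4r^2)$. With derivatives taken with respect to $g_2$, Eq.~\eqref{EYMd} becomes
\begin{equation}\label{red}
\begin{gathered}
\nabla^a(e^\phi\nabla_aw)=-r^{-2}e^\phi w(1-w^2),\qquad \nabla^a(r^2\nabla_a\phi)=e^\phi|\nabla w|^2+2Z,\\
\nabla^a\nabla_ar^2=2(1-cZ),\qquad \nabla^2r(X,X)=-\tfrac c4r\big((X\phi)^2+2r^{-2}e^\phi(Xw)^2\big)
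\end{gathered}
\end{equation}
for all null vectors $X$. The angular Einstein equation follows from the Bianchi identity wherever $dr\ne0$.

We insert \eqref{css}, write $'=d/d\eta$, and set $\tilde k=\frac12\chi'^2+4Pw'^2$. The first three equations give
\begin{equation}\label{eta1}
\chi''+2y\chi'=4Pw'^2+2f\big((1+c)Z-1\big),\qquad w''+(2y+\chi')w'=-fw(1-w^2),
\end{equation}
and $y'+2(y^2-1)=f(1-cZ)$. The last equation, with $X=\partial_\sigma\pm\partial_\eta$, reads
\[
y'+\tfrac c2\tilde k=(1\pm y)\big(\kappa(1\pm y)\pm(f'/f-c\chi')\big).
\]
Therefore the metric equations are
\begin{equation}\label{eta2}
y'=-\kappa(y^2-1)-\tfrac c2\tilde k,\qquad f'=(c\chi'-2\kappa y)f,\qquad f(1-cZ)=(1+c)(y^2-1)-\tfrac c2\tilde k .
\end{equation}
These formulas hold for either sign of $f$, and $|\nabla r|^2=(y^2-1)/f=a/b$. Substituting $d/d\eta=-y\,d/ds$ gives \eqref{sys} and \eqref{con}.

From the equations for $\chi$ and $w$ we obtain
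\begin{equation}\label{kdot}
\dot k=2\Theta k+2b\big((1+c)Z-1\big)\dot\chi-8bPw(1-w^2)\dot w=2\Theta k+2b\dot Z-2b(1-cZ)\dot\chi .
\end{equation}
Let $\mathcal C=(1+c)a-\frac c2k-b(1-cZ)$. Using \eqref{kdot} and the equation for $a$, we find
\[
\dot{\mathcal C}=2\Theta\,\mathcal C-(1-cZ)\big[\dot b-b(c\dot\chi+2\Theta-2-2c)\big].
\]
So \eqref{sys} propagates the constraint. Conversely, where $cZ\neq1$, the equation for $b$ follows from the constraint and the other three equations.

\begin{proof}[Proof of Theorem \ref{T1} for $\gamma\le1$]
Between the center and the past light cone, $\partial_\sigma$ is timelike, so $f>0$. Since $|\nabla r|^2>0$, we have $y^2>1$. If $\eta$ increases outwards, then $y>1$. As $\kappa\le0$, Eq.~\eqref{eta2} shows that $fe^{-c\chi}$ is nondecreasing. On a smooth past light cone, however, $f$ tends to zero while $\chi$ stays finite. This is a contradiction.
\end{proof}

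\section{Solutions near the past light cone}\label{S3}

Let $\nu=1/\kappa>1$. Put $j=\nu$ if $\nu\in\N$, and $j=0$ otherwise.

\begin{lemma}\label{Lloc}
For small $p=(p_1,p_2)$ there is a solution of \eqref{sys}--\eqref{con} such that $\bu$, $a/\xi$ and $b/\xi$ are analytic in $(\xi,p)$ near $(0,0)$, and
\[
\bu=\bu_*+\xi^j\big(p+O(|p|\xi)\big),\qquad a/\xi=1\ \text{ and }\ b/\xi>0\ \text{ at }\xi=0 .
\]
The function $w$ is odd in $p_1$, and $p=0$ gives \eqref{triv}. For $\xi<0$, the same functions solve \eqref{sys}--\eqref{con} with $|\xi|=e^{2\kappa s}$.
\end{lemma}

\begin{proof}
We use the Briot--Bouquet theorem \cite[Ch.~4]{IKSY} in the following form. Let $G$ and $X_0$ be analytic with $G(0,X_0(p))=0$. Assume that no eigenvalue of $\partial_XG(0,X_0(0))$ is a positive integer. Then, for small $p$, the system $\xi X_\xi=G(\xi,X)$ has a unique analytic solution with $X(0)=X_0(p)$, and this solution is analytic in $p$. (The operator $\xi\partial_\xi-\partial_XG(0,X_0(p))$ is boundedly invertible on power series without constant term, normed by $\sum|X_i|\epsilon^i$. For small $\epsilon$ the contraction principle applies, uniformly for small complex $p$.)

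We eliminate $b$ by \eqref{con} and set $\alpha=a/\xi$. Since $d/ds=2\kappa\xi\partial_\xi$ and $\Theta=2-\kappa a-\frac c2k$, the system becomes
\[
\xi\bu_{\xi\xi}+(1-\nu)\bu_\xi=H(\bu,\alpha)+\xi R_1(\xi,\bu,\bu_\xi,\alpha),\qquad \alpha_\xi=R_2(\xi,\bu,\bu_\xi,\alpha).
\]
Here $H,R_1,R_2$ are analytic, $H(\bu_*,\alpha)=0$, and $R_1=0$ when $\bu_\xi=0$.

If $\nu\notin\N$, we take $X=(\bu,\bu_\xi,\alpha)$ and $X_0=\big(\bu_*+p,\,H(\bu_*+p,1)/(1-\nu),\,1\big)$. The eigenvalues are $0$ and $\nu-1$.

If $\nu\in\N$, we write $\bu=\bu_*+\xi^\nu\mathbf v$. Then $(\xi\partial_\xi+\nu)(\xi\mathbf v_\xi)$ and $\xi\alpha_\xi$ are $\xi$ times analytic functions of $\xi$ and $X=(\mathbf v,\xi\mathbf v_\xi,\alpha)$. We take $X_0=(p,0,1)$. The eigenvalues are $0$ and $-\nu$.

The statements on parity and on $p=0$ follow from uniqueness.
\end{proof}

We continue these solutions in $s$ by \eqref{sys}. As long as they exist, $b>0$ and $a<1$, because $b$ and $1-a$ solve linear homogeneous equations. By \eqref{con}, $a$ stays positive and $\frac{d}{ds}\log\frac a{1-a}\ge2\kappa$. Hence
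\begin{equation}\label{alow}
0<a<1,\qquad b>0,\qquad \frac a{1-a}\ge e^{2\kappa s}.
\end{equation}

The function $W=w/p_1$ is smooth in $(s,p)$, also at $p_1=0$. It is positive for $s\ll0$ and solves
\[
\ddot W=(\Theta-\dot\chi)\dot W-b(1-w^2)W .
\]
We define the Pr\"ufer angle $\omega(s;p)$ by $(W,\dot W)\in\R_+(\cos\omega,-\sin\omega)$, with $|\omega|<\pi/2$ for $s\ll0$. Then
\[
\dot\omega=\sin^2\omega+(\Theta-\dot\chi)\sin\omega\cos\omega+b(1-w^2)\cos^2\omega .
\]
While $|w|<1$, the angle crosses multiples of $\pi/2$ only upwards. In particular, $\omega(L)=n\pi$ means that $\dot W(L)=0$ and that $W$ has exactly $n$ zeros in $(-\infty,L)$.

Let $\hat\chi=\partial_{p_2}\chi|_{p=0}$.

\begin{lemma}\label{Llin}
There are $s_1\in\R$ and a closed disc $D=\{|p|\le\delta\}$ with the following properties.
\begin{enumerate}
\item[(a)] For $p\in D$ the solution exists on $(-\infty,s_1]$, with $|w|<1$ there and $Z<1$ at $\xi=0$.
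\item[(b)] We have $\dot{\hat\chi}\ne0$ on $[s_1,\infty)$. If $p\in D$ and $p_1=0\neq p_2$, then $(\chi-\chi_*)\dot\chi>0$ at every $s\ge s_1$ where the solution exists.
\item[(c)] We have $\omega(s;0)\to\infty$ as $s\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p_1=0$ we have $w\equiv0$. The function $\psi=\chi-\chi_*$ and its linearization satisfy
\[
\ddot\psi=\Theta\dot\psi+2b(e^\psi-1),\qquad \ddot{\hat\chi}=\Theta\dot{\hat\chi}+2b\hat\chi .
\]
For either equation, once the product of the solution and its derivative is positive, it stays positive. It therefore suffices to find $s_1$ with $\hat\chi\dot{\hat\chi}>0$ at $s_1$. Then (a) and (b) follow for small $\delta$ by smooth dependence on $p$.

If $\nu\in\N$, then $\hat\chi=\xi^\nu(1+O(\xi))$, and any very negative $s_1$ will do. Suppose $\nu\notin\N$. On the trivial solution $y=\sqrt{1+\xi}$. With $\beta=2\nu-1$, the linearization of \eqref{eta1} is
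\[
(y^2-1)\hat\chi_{yy}+2(1-\nu)y\hat\chi_y=2\beta^2\hat\chi .
\]
The analytic solution with value $1$ at $y=1$ is ${}_2F_1\big(-2\beta,\beta;1-\nu;\frac{1-y}2\big)$. By \cite[\S15.8]{NIST},
\[
\hat\chi\sim\frac{\Gamma(1-\nu)\,\Gamma(3\beta)}{\Gamma(\beta)\,\Gamma(3\nu-1)}\Big(\frac y2\Big)^{2\beta}\qquad(y\to\infty).
\]
The coefficient is nonzero. Thus $|\hat\chi|\to\infty$, and a suitable $s_1$ exists.

For $p=0$, the coefficients of the equation for $W$ converge to those of
\begin{equation}\label{osc}
\ddot W-(1+c)\dot W+(1+c)^2W=0 .
\end{equation}
Its characteristic roots are $(1+c)(1\pm i\sqrt3)/2$. Hence $\dot\omega$ is bounded below by a positive constant for large $s$, which proves (c).
\end{proof}

\section{ODE analysis inside the light cone}\label{S4}

\subsection{A priori bounds}
Let $n\geq1$. We call $(L,p)\in[s_1,\infty)\times D$ a \emph{Neumann pair of index $n$} if the solution exists on $(-\infty,L]$, satisfies $|w|<1$ there, and
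\[
\omega(L;p)=n\pi,\qquad \dot\chi(L;p)=0 .
\]
In particular, $k(L)=0$. Define $s_0$ by $e^{2\kappa s_0}=7$. By \eqref{alow}, $a\ge7/8$ for $s\ge s_0$.

\begin{lemma}\label{Lap}
Every Neumann pair satisfies, on $(-\infty,L]$,
\begin{equation}\label{B}
|w|<1,\qquad Z\le1,\qquad k\le7/\kappa^2,\qquad b\le2/\kappa,\qquad b\ge\tfrac14\ \text{ for }s\ge s_0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $h=\log(1-w^2)$ and $z=\log Z=\chi+2h$. From \eqref{sys},
\[
\ddot h=(\Theta-\dot\chi)\dot h+2bw^2-\frac{2\dot w^2}{1-w^2}-\dot h^2,
\]
and therefore
\[
\ddot z=(\Theta-2\dot h)\dot z+2\dot h^2+\frac{4\dot w^2(Z-1+w^2)}{(1-w^2)^2}+2b\big((1+c)Z-1+2w^2\big).
\]
Suppose $\sup Z>1$. Since $Z<1$ at $s=-\infty$, the supremum is attained. At that point $\dot z=0$, also if it is the endpoint $L$. The identity then gives $\ddot z>0$, which is impossible at a maximum. Hence $Z\le1$. It follows that $b\le2/\kappa$ and $\kappa b\le\Theta\le2$.

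By \eqref{kdot}, $Z\le1$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{force}
|\dot k-2\Theta k|\le b\big(2|\dot\chi|+8\sqrt P|\dot w|\big)\le5b\sqrt k .
\end{equation}
So $\dot k\ge b\sqrt k\,(2\kappa\sqrt k-5)$. If $k>7/\kappa^2$ at some point, then $k$ increases from there on, contradicting $k(L)=0$.

Finally, \eqref{con} gives $\frac c2k\le1+c$, so $c|\dot\chi|\le2\sqrt{c(1+c)}\le1+2c$. For $s\ge s_0$ this yields
\[
\dot b/b=c\dot\chi+2\kappa-4a+2b(1-cZ)\le3-4a+2b\le2b-\tfrac12 .
\]
If $b<\frac14$ at such a point, then $b$ decreases from there on. But $k(L)=0$ and \eqref{con} give $b(L)\ge a(L)\ge\frac78$.
\end{proof}

The bounds \eqref{alow} and \eqref{B} confine $(\chi,w,\dot\chi,\dot w,a,b)$ to a compact set on each bounded interval, uniformly in $p\in D$. By continuous dependence, a limit of such solutions exists on the limiting interval and satisfies $|w|\le1$. If it had $|w|=1$ at a point where $\dot w=0$, then $w\equiv\pm1$ by uniqueness, which Lemma \ref{Llin}(a) excludes. Consequently, \emph{the Neumann pairs of a given index form a closed set}.

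\subsection{Passage to the limit}
We use the quantity $K=\chi+c^{-1}\log(a/b)$. By \eqref{sys} and \eqref{con},
\begin{equation}\label{K}
\dot K=k/a\ge0 .
\end{equation}
There is a constant $C_1=C_1(c)$ such that \eqref{B} implies $|K-\chi|\le C_1$ for $s\ge s_0$.

\begin{lemma}\label{Llim}
Let $p_i\to p$ in $D$ and $L_i\to\infty$, where $L_i=\infty$ is allowed. Assume that the solution with parameter $p_i$ satisfies \eqref{B} on $(-\infty,L_i)$. Then the solution with parameter $p$ exists on $\R$ and satisfies \eqref{B}.

If $p\ne0$, then $\chi\to\infty$ and $w^2\to1$ as $s\to\infty$, and $W$ has finitely many zeros. Moreover, for large $i$, the function $W_i$ has the same number of zeros in $(-\infty,L_i)$ as $W$ has in $\R$.
\end{lemma}

\begin{proof}
The first claim follows from the preceding paragraph.

Suppose that $K$ is bounded above. Then all unknowns are bounded on $[s_0,\infty)$, and so are their derivatives. By \eqref{K}, $k$ is integrable. Hence $\dot\bu\to0$, and then $\ddot\bu\to0$. Since $b\ge\frac14$, Eq.~\eqref{sys} gives $(1+c)Z\to1$ and $w(1-w^2)\to0$. As $\chi$ is bounded, it follows that $\bu\to\bu_*$.

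Thus $w$ solves a linear equation whose coefficients converge to those of \eqref{osc}. Both roots of \eqref{osc} have positive real part, so some positive definite quadratic form in $(w,\dot w)$ is nondecreasing for large $s$. Since it tends to zero, $w\equiv0$, that is, $p_1=0$. As $\chi\to\chi_*$, Lemma \ref{Llin}(b) forces $p=0$.

So if $p\ne0$, then $K\to\infty$. Hence $\chi\to\infty$, and $Z\le1$ gives $w^2\to1$. Choose $S\ge s_0$ with $K(S)>C_1$. For large $i$ we also have $K_i(S)>C_1$, and so $\chi_i>0$ on $[S,L_i)$ by monotonicity. At a zero of $w_i$ we would have $e^{\chi_i}=Z_i\le1$. Hence $W_i$ has no zero in $[S,L_i)$, and likewise $W$ has none in $[S,\infty)$. The numbers of zeros in $(-\infty,S)$ agree for large $i$, because $\omega(S;p_i)\to\omega(S;p)$ and $W(S)\neq0$.
\end{proof}

\subsection{Proof of Proposition \ref{P}}
\emph{Step 1: excluding the boundary.} The indices of Neumann pairs with $|p|=\delta$ are bounded. Otherwise there is a sequence $(L_i,p_i)$ of such pairs with indices tending to infinity, $p_i\to p\neq0$, and $L_i\to L\le\infty$. If $L<\infty$, then $\omega(L_i;p_i)$ converges to the finite number $\omega(L;p)$. If $L=\infty$, Lemma \ref{Llim} bounds the indices. Both cases are contradictory.

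From now on, $n$ exceeds this bound and satisfies $n\pi>\max_{p\in D}\omega(s_1;p)$. By Lemma \ref{Llin}(c), there is a unique $L_n>s_1$ with $\omega(L_n;0)=n\pi$.

\emph{Step 2: for every $L_*>L_n$ there is a Neumann pair $(L_*,p)$ of index $n$.} Let
\[
M=[s_1,L_*]\times\{p\in D:p_1\ge0\}.
\]
Let $O\subset M$ be the relatively open set of $(L,p)$ for which the solution exists on $(-\infty,L]$ with $|w|<1$. On $O$ we consider the smooth map
\[
G(L,p)=\big(\omega(L;p)-n\pi,\ \dot\chi(L;p)\big)\in\R^2 .
\]
Its zero set $\Sigma$ consists of the Neumann pairs of index $n$ in $M$, so it is compact. By Step 1, $\Sigma$ misses the faces $\{L=s_1\}$ and $\{|p|=\delta\}$.

By Lemma \ref{Llin}(b), $\Sigma$ meets the face $\{p_1=0\}$ only at $(L_n,0)$. At this point the Jacobian of $G$ with respect to $(L,p_2)$ is triangular. Its diagonal entries are $b(L_n)>0$ and $\dot{\hat\chi}(L_n)\ne0$.

Suppose that $\Sigma$ also misses $\{L=L_*\}$. Choose a relatively open neighborhood $\mathcal V$ of $\Sigma$ whose closure is contained in $O$ and misses $\{L=s_1\}$, $\{L=L_*\}$ and $\{|p|=\delta\}$. Then $\mathcal V$ is a three-manifold with boundary $\mathcal V\cap\{p_1=0\}$, and $G\neq0$ on the compact set $\overline{\mathcal V}\setminus\mathcal V$.

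For small $e\in\R^2$, the equation $G=e$ has no solution in $\overline{\mathcal V}\setminus\mathcal V$. It has exactly one solution on the boundary of $\mathcal V$, and that solution is nondegenerate. By Sard's theorem we may take $e$ to be a regular value. Then $G^{-1}(e)\cap\mathcal V$ is a compact one-manifold with exactly one boundary point. This is impossible \cite[\S2]{Mil}.

\emph{Step 3: the limit $L_*\to\infty$.} Along a sequence $L_i\to\infty$, the parameters $p_i$ from Step 2 converge to some $p^{(n)}\in D$. For each $s$ and large $i$ we have $\omega(s;p_i)\le n\pi$. By Lemma \ref{Llin}(c), $p^{(n)}\neq0$. Lemma \ref{Llim} now gives the asserted properties of the solution.

Finally, suppose a subsequence of $p^{(n)}$ had a nonzero limit. Then Lemma \ref{Llim}, with $L_i=\infty$, would bound $n$ along this subsequence. Hence $p^{(n)}\to0$. \qed

\section{Regularity at the center}\label{S5}

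We fix a solution from Proposition \ref{P}. Replacing $w$ by $-w$ if necessary, we assume $w\to1$. Put
\[
\zeta=e^{-2s},\qquad \Phi=\chi-2s,\qquad \Psi=(1-w)/\zeta,\qquad \Lambda=(1-a)/\zeta .
\]

\begin{lemma}\label{Lcen}
The functions $\Phi,\Psi,\Lambda,b$ are $C^\infty$ in $\zeta$ up to $\zeta=0$. At $\zeta=0$ we have $\Lambda>0$ and $b=1$.
\end{lemma}

\begin{proof}
\emph{Decay.} The function $v=\sqrt P\,(1-w)$ is positive and, for large $s$, at most $1$. By \eqref{sys},
\[
\ddot v-\Theta\dot v=\Big[b\big(w(1+w)+(1+c)Z-1\big)+2P\dot w^2+\tfrac14\dot\chi^2\Big]v .
\]
The bracket is bounded, and it is at least $\frac18$ for large $s$. Since $0<\Theta\le2$, the functions $e^{\pm s/20}$ are supersolutions of $\partial_s^2-\Theta\partial_s-\frac18$. Comparison with $Ce^{-s/20}+\epsilon e^{s/20}$, followed by $\epsilon\to0$, gives $v\lesssim e^{-s/20}$. The equation gives the same bound for $\dot v$.

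Let $\varepsilon=\min\{\frac1{20},2\kappa\}$. Together with \eqref{alow}, these bounds show that $Z$, $P\dot w^2$, $1-w$ and $1-a$ are $O(e^{-\varepsilon s})$. Hence $\Theta=b+O(e^{-\varepsilon s})$ and
\[
\ddot\Phi=b\,\dot\Phi+O(e^{-\varepsilon s}).
\]
Since $\dot\Phi$ is bounded and $b\ge\frac14$, integration from infinity gives $\dot\Phi=O(e^{-\varepsilon s})$. By \eqref{con}, both $b$ and $\Theta$ equal $1+O(e^{-\varepsilon s})$. As $\dot\Lambda=2(\Theta-1)\Lambda$, the functions $\Phi$ and $\Lambda$ converge, the latter to a positive limit.

The function $d=1-w$ solves
\[
\ddot d+\big(1+O(e^{-\varepsilon s})\big)\dot d-\big(2+O(e^{-\varepsilon s})\big)d=0 .
\]
The limiting roots are $1$ and $-2$, and $d$ is bounded. By Levinson's theorem \cite[Ch.~3, \S8]{CL}, $\Psi$ converges and $\dot\Psi\to0$.

\emph{Smoothness.} We have
\[
Z=\zeta e^\Phi\Psi^2(2-\zeta\Psi)^2,\qquad P\dot w^2=\zeta e^\Phi(\dot\Psi-2\Psi)^2 .
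\]
Put $Y=(\Phi,\Psi,\Lambda)$ and $\mathcal B(x)=1-cx-\frac c4x^2$. By \eqref{con}, both $b$ and $\Theta$ equal $\mathcal B(\dot\Phi)$ plus $\zeta$ times a smooth function of $(\zeta,Y,\dot\Phi,\dot\Psi)$. Thus $\ddot\Phi=\mathcal B(\dot\Phi)\dot\Phi+O(\zeta)$, which gives $\dot\Phi=O(\zeta)$. The equation for $w$ then reads $\ddot\Psi=3\dot\Psi+O(\zeta)$, so $\dot\Psi=O(\zeta)$.

The functions $Q=(Q_1,Q_2)=(\dot\Phi,\dot\Psi)/\zeta$ are therefore bounded. They satisfy a system of the form
\begin{align*}
Y_\zeta&=G_0(\zeta,Y,Q),\\
2\zeta\partial_\zeta Q_1+3Q_1&=G_1(Y)+\zeta\tilde G_1(\zeta,Y,Q),\\
2\zeta\partial_\zeta Q_2+5Q_2&=G_2(Y,Q_1)+\zeta\tilde G_2(\zeta,Y,Q),
\end{align*}
where all functions on the right are smooth. The bounded solution of $2\zeta q_\zeta+\mu q=H$, with $\mu>0$, is
\[
q(\zeta)=\tfrac12\int_0^1t^{\mu/2-1}H(t\zeta)\,dt .
\]
So $Y$, then $Q_1$, then $Q_2$ extend continuously to $\zeta=0$.

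Suppose $(Y,Q)\in C^m$ up to $\zeta=0$. The equations give $Y\in C^{m+1}$ and $\zeta Q_\zeta\in C^m$. Hence $\zeta\tilde G_i(\zeta,Y,Q)\in C^{m+1}$. The integral formula gives $Q_1\in C^{m+1}$, and then $Q_2\in C^{m+1}$. The lemma follows by induction.
\end{proof}

With $\varrho=e^{-s}$, so that $\zeta=\varrho^2$, the solution reads
\[
g=e^{2\sigma}\Big(-\frac b\Lambda\,d\sigma^2+b\,d\varrho^2+\varrho^2\gS\Big),\qquad e^\phi=4e^{2\sigma+\Phi},\qquad w=1-\varrho^2\Psi .
\]
By Lemma \ref{Lcen}, $g$ and $\phi$ are smooth in Cartesian coordinates $x$ with $|x|=\varrho$. The connection is gauge equivalent to $\pm\Psi(|x|^2)\,\epsilon_{ajk}x^k\tau_a\,dx^j$, which is smooth as well.

We let $\sigma$ decrease towards the future. The proper time left along the center is $t=e^\sigma/\sqrt{\Lambda(0)}$, and $\phi=2\log t+\text{const}$ there. The trace of the Einstein equations gives
\[
R=\tfrac c2|\nabla\phi|^2=-2c/t^2\qquad\text{at the center}.
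\]

\section{The exterior region -- Proof of Theorem \ref{T1}}\label{S6}

The function $\tau=\sigma+\eta$ is constant on outgoing light cones. We have $d\tau=d\sigma-ds/y$, with $y=(1-a)^{-1/2}$. After fixing the additive constant in $\tau$,
\[
g=r^2\Big(-by^2\,d\tau^2-\frac{by}{\kappa\xi}\,d\tau\,d\xi+\gS\Big),\qquad \log r=\tau+\int_0^\xi\frac{\sqrt{1-a}-1}{2\kappa\xi'}\,d\xi' .
\]
By Lemma \ref{Lloc}, the solution is analytic and the metric is nondegenerate across $\xi=0$. This hypersurface is the past light cone of $\mathcal O$.

For small $\xi<0$ we have $a,b<0$. There we define $\eta$ by $d\eta=-ds/y$ and put $\sigma=\tau-\eta$. We obtain a solution of \eqref{eta1}--\eqref{eta2} with $f<0$ and $0<y<1$. Along outgoing rays, $\eta$ now decreases from $+\infty$. For $p=0$ this solution is
\[
y=\tanh\kappa\eta,\qquad f=-(1+c)^2(1-y^2),\qquad \bu=\bu_*,\qquad \eta\in\R .
\]

\begin{lemma}\label{Lext}
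For small $|p|$, the exterior solution exists for all $\eta\in\R$ and satisfies $f<0$, $|y|<1$, $|w|<1$ and $P<1$. As $\eta\to-\infty$, $f$ tends to zero exponentially, and
\[
1+y\simeq|f|,\qquad |\chi'|+|w'|\lesssim|f| .
\]
\end{lemma}

\begin{proof}
Fix $\eta_1\ll0$. By Lemma \ref{Lloc} and continuous dependence, for small $|p|$ the solution is as close as we wish to the trivial one between the cone and $\eta_1$. In particular, the inequalities
\begin{equation}\label{boot}
y\le-\tfrac34,\qquad |w|<1,\qquad P<1,\qquad |\chi'|\le\tfrac\kappa2,\qquad \tilde k\le(5f/c)^2
\end{equation}
hold strictly at $\eta_1$.

As long as they hold, \eqref{eta2} gives $f'/f\ge\kappa$. As in \eqref{force}, we also have $|\tilde k'+4y\tilde k|\le5|f|\sqrt{\tilde k}$. At a point where $\tilde k=(5f/c)^2$, it follows that
\[
\big(\log(\tilde k/f^2)\big)'\ge-4cy-2c|\chi'|-c>0 .
\]
So the last inequality in \eqref{boot} persists as $\eta$ decreases. Consequently
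\[
|\chi'|+\sqrt P\,|w'|\lesssim|f|\le|f(\eta_1)|\,e^{\kappa(\eta-\eta_1)},
\]
and $\bu$ changes by $O(|f(\eta_1)|)$. The constraint in \eqref{eta2} gives
\[
(1+c)(1-y^2)=(1-cZ)|f|-\tfrac c2\tilde k\simeq|f| .
\]
If $\eta_1$ was chosen sufficiently negative, these estimates improve the remaining inequalities in \eqref{boot}. Hence they hold for all $\eta\le\eta_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} for $\gamma>1$]
Choose $n_0$ so large that Proposition \ref{P} holds and Lemma \ref{Lext} applies to $p^{(n)}$ for all $n\ge n_0$. Property (i) was proved in Section \ref{S5}. Property (ii) follows from Proposition \ref{P} and the form of the metric near $\xi=0$.

The quantity $|\nabla r|^2=a/b=(y^2-1)/f$ is positive inside, on and outside the past light cone. Along an outgoing ray, $d\log r=(y-1)\,d\eta$. In the exterior $\eta\to-\infty$ and $y\to-1$, so $r\to\infty$. This proves (iii).
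\end{proof}

\section{Asymptotically flat data -- Proof of Theorem \ref{T2}}\label{S7}

\subsection{The truncated data}
Take a solution from Theorem \ref{T1} and a number $\eta_2\ll0$. Let $S$ be the exterior sphere with $\eta=\eta_2$ and $r=1$. Let $C$ be the outgoing cone through $S$, and let $\underline C$ be the future ingoing cone from $S$.

Along $\underline C$ we have $d\log r=(1+y)\,d\eta$, while $\eta$ and $\tau$ decrease to $-\infty$. So $\underline C$ meets every outgoing cone to the future of $C$. By Lemma \ref{Lext}, $r$ decreases along $\underline C$ to $1-\epsilon$, where $\epsilon\to0$ as $\eta_2\to-\infty$.

Along the two null directions, $d\bu/d\log r=\bu'/(y\pm1)$. By Lemma \ref{Lext}, the functions $\phi,w$ and their $r$-derivatives are bounded on $\underline C$ and on $C\cap\{1\le r\le2\}$. On the same sets, $N:=|\nabla r|^2\simeq1$. All these bounds are uniform in $\eta_2$.

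We keep the solution to the past of $\underline C$ and change the data on $C\cap\{r\geq1\}$. Fix a smooth function $\psi(r)\in[0,1]$ which equals $1$ near $r\le1$ and $0$ for $r\ge2$. We replace $\phi$ and $w$ by
\[
\psi\phi+(1-\psi)\phi|_{S}\qquad\text{and}\qquad\psi w+1-\psi .
\]
Since $P<1$, the new data still satisfy $Z\le1$. The metric on $C$ is determined by the constraint, which by \eqref{red} is the linear equation
\[
\partial_r(rN)=1-cZ-\tfrac c4N\big(r^2\phi_r^2+2e^\phi w_r^2\big).
\]
Because $1-cZ\ge\kappa$, we get $N\simeq1$ on $r\ge1$, uniformly in $\eta_2$. For $r\ge2$ we have $w=1$, the dilaton is constant, and so is the Hawking mass $m=\frac r2(1-N)$. This proves (i).

\subsection{The evolution}
We write $g_2=-2\Omega\,dU\,dV$. We choose coordinates such that $C=\{U=0\}$ with $r=V$, and $\underline C=\{V=1\}$ with $r=1-U$. Put
\[
\lambda=r_V,\qquad \mu=-r_U,\qquad \varpi=\frac{2m/r-cZ}{rN},\qquad\text{so that}\qquad \Omega=\frac{2\lambda\mu}N .
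\]
Then \eqref{red} becomes
\begin{gather*}
(\log\mu)_V=\lambda\varpi,\qquad (\log\lambda)_U=-\mu\varpi,\\
m_V=\tfrac c2\lambda Z+\tfrac{cN}{8\lambda}\big(r^2\phi_V^2+2e^\phi w_V^2\big),\qquad m_U=-\tfrac c2\mu Z-\tfrac{cN}{8\mu}\big(r^2\phi_U^2+2e^\phi w_U^2\big),\\
(r\phi_U)_V-\mu\phi_V=(r\phi_V)_U+\lambda\phi_U=r^{-1}\big(e^\phi w_Uw_V-\Omega Z\big),\\
2w_{UV}+\phi_Uw_V+\phi_Vw_U=r^{-2}\,\Omega\,w(1-w^2).
\end{gather*}
Each of $r,\lambda,\mu,m,\phi,w,\phi_U,\phi_V,w_U,w_V$ obeys an ODE along one of the null directions, with a right-hand side that is smooth in these unknowns. By the standard iteration for such characteristic problems, there is a unique smooth solution. It continues as long as the unknowns stay bounded and $r,\lambda,\mu,N$ stay bounded away from zero. Near $\underline C$ it agrees with the self-similar solution, because the data are unchanged near $S$.

We claim that the solution exists on $[0,\epsilon)\times[1,\infty)$ if $\epsilon$ is small. Consider the quantities
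\begin{equation}\label{list}
\phi,\qquad w,\qquad \log\lambda,\qquad \log N,\qquad m,\qquad r^2\phi_V,\qquad r^2w_V .
\end{equation}
On $U=0$ they are bounded by a constant $A_0$ independent of $\eta_2$. Assume that they are bounded by $A_0+1$ on a rectangle $[0,U_1]\times[1,V_1]$ with $U_1<\epsilon\le\frac12$. The constants below depend only on $c$, on $A_0$ and on the bounds on $\underline C$.

We have $r\simeq V$ and $Z,\varpi=O(r^{-2})$. Integrating in $V$ gives $\mu\simeq1$, and hence $\Omega\simeq1$. The pair $(r\phi_U,w_U)$ solves a linear system in $V$ whose coefficients and sources are $O(r^{-2})$. By Gronwall's inequality,
\[
|r\phi_U|+|w_U|\lesssim1 .
\]
The equations now show that the $U$-derivative of each quantity in \eqref{list} is $O(1)$. For the last two we use
\[
(r^2\phi_V)_U=-\lambda r\phi_U-\mu r\phi_V+e^\phi w_Uw_V-\Omega Z,\qquad w_{UV}=O(r^{-2}).
\]
Thus the quantities \eqref{list} are bounded by $A_0+O(\epsilon)\le A_0+\frac12$, once $\eta_2$ is sufficiently negative. The claim follows by continuity.

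\subsection{Conclusion}
Together with the self-similar region to the past of $\underline C$, we have obtained a smooth development of the data. It satisfies (ii). It is foliated by the outgoing cones $\{U=\text{const}\}$, $0\le U<\epsilon$, whose vertices exhaust the center up to $\mathcal O$. A larger spherically symmetric development would contain a cone with $U\geq\epsilon$, and hence a regular continuation of the center. Since $R$ is unbounded along the center, there is none. So this is the maximal development.

We have $N>0$ everywhere, and $\Omega\simeq1$ for $V\ge1$. The null vector fields $\Omega^{-1}\partial_V$ and $\Omega^{-1}\partial_U$ are geodesic. The outgoing geodesics therefore have affine length $\int^\infty\Omega\,dV=\infty$, which proves (iii).

On $C$ we have $g(\Omega^{-1}\partial_U,\partial_r)=-1$. The ingoing geodesics with this normalization have affine length
\[
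\int_0^\epsilon\Omega(U,V)\,dU\lesssim\epsilon,
\]
uniformly in $V\ge1$. This proves (iv). \qed

\end{document}
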